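\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\newtheorem{corollaryA}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cores}{\mathrm{cor}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
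\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bi}{\mathbf{i}}
\numberwithin{equation}{section}

\title[The ETNC for Kummer extensions]{The equivariant Tamagawa number conjecture\\ for Kummer extensions in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p \geq 5$ be a prime, let $K$ be a number field of any signature and let
$L = K(\zeta_p, \sqrt[p]{a})$ with $a \in K^{\times}$. Under purely local
hypotheses we prove the equivariant Tamagawa number conjecture at $s=0$ for
$L/K(\zeta_p)$, and we reduce the conjecture for the non-abelian extension $L/K$
to that for $K(\zeta_p)/K$. The proof rests on a reciprocity law for class
numbers and units, which we deduce from a residue theorem for the $p$-torsion in
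arithmetic subgroups of $\GL_p(K)$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $L/K$ be a finite Galois extension of number fields with Galois group $G$.
The analytic class number formula determines the leading term at $s=0$ of the
Artin $L$-series of each permutation character of $G$. Tate \cite{Tate} deduced
from it the strong Stark conjecture for all rational-valued characters. The
equivariant Tamagawa number conjecture (ETNC) of Burns and Flach \cite{BF} for the
pair $(h^0(\Spec(L)), \Z[G])$ goes further: it predicts congruences between the
leading terms of different characters. It is the assertion that a canonical
element $T\Omega(L/K)$ of the relative algebraic $K$-group $K_0(\Z[G],\R)$ is zero.

The general results on these congruences depend on the archimedean places. The
ETNC holds if $L$ is abelian over $\Q$ \cite{BG, Flach}, and in many cases if $L$
is abelian over an imaginary quadratic field \cite{Bley}; here one has cyclotomic
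or elliptic units. For CM-extensions of totally real fields one has non-zero
$L$-values at $s=0$. Building on the work of Dasgupta and Kakde \cite{DK}, Nickel
\cite{Nickel} proved the strong Stark conjecture for totally odd characters away
from $2$, together with many cases of the minus part of the ETNC. For abelian
CM-extensions the minus part is now known by work of Bullach, Burns, Daoud and Seo
\cite{BBDS} and of Dasgupta, Kakde and Silliman \cite{DKS}. More recently,
Radchenko and Wheeler \cite{RW} have shown that Stark's numbers for real quadratic
fields are algebraic. Over a general number field no special units are known, and
as soon as there is a complex place all non-trivial irreducible $L$-series vanish
at $s=0$.

In this article we prove the ETNC for a family of extensions over base fields of
arbitrary signature. Our main result is as follows.

\begin{theoremA} \label{thm:main}
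Let $p \geq 5$ be a prime and let $\zeta$ be a primitive $p$-th root of unity. Let
$K$ be a number field and let $a \in K^{\times}$ be such that
$L = K(\zeta, \sqrt[p]{a})$ has degree $p(p-1)$ over $K$. Suppose that
\begin{enumerate}
\item[(i)] $L$ has only one $p$-adic place and contains no root of unity of order $p^2$;
\item[(ii)] each finite place $v \nmid p$ of $K$ that ramifies in $L$ has norm
$N(v) \equiv 1 \bmod p$.
\end{enumerate}
Put $G = \Gal(L/K)$ and identify $\Gal(K(\zeta)/K)$ with
$\Delta = \Gal(L/K(\sqrt[p]{a}))$. Then
\[
T\Omega(L/K) = \Ind_{\Delta}^G \, T\Omega(K(\zeta)/K).
\]
\end{theoremA}

There is no assumption on class numbers, on $\mu$-invariants or on $p$-adic
regulators. For example, let $K$ be any number field in which $p$ is inert. Then
the hypotheses hold for $a = pc$, where $c$ is a unit of $K$ or, more generally,
an integer of $K$ all of whose prime divisors have norm $1$ modulo $p$.

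\begin{corollaryA} \label{cor:cyclic}
In the situation of Theorem \ref{thm:main}, the ETNC holds for the cyclic
extension $L/K(\zeta)$. In particular, so does the Rubin--Stark conjecture.
\end{corollaryA}

The $L$-series of the non-trivial characters of $L/K(\zeta)$ vanish to order
$(p-1)[K:\Q]/2$ at $s=0$. For the non-abelian extension we obtain the following.

\begin{corollaryA} \label{cor:nonabelian}
Let $L/K$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item The ETNC holds for $L/K$ if and only if it holds for $K(\zeta)/K$. In
particular, it holds if $K$ is abelian over $\Q$.
\item If $p \in \{5,7,11\}$, then Chinburg's $\Omega(3)$-conjecture \cite{Chinburg}
holds for $L/K$, with no further condition on $K$.
\end{enumerate}
\end{corollaryA}

The group $G$ is the group of affine transformations of $\F_p$. The closest
earlier work is due to Johnston and Nickel. They treat such extensions of $\Q$ away
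from $p$ in \cite{JN16}, and they study the $p$-part for totally real fields by
means of $p$-adic $L$-functions in \cite{JN20}. Away from $p$ we follow
\cite{JN16}. What remains is a single congruence modulo $p$ between the class
number and units of $K(\sqrt[p]{a})$ and those of $K(\zeta)$. We express it as a
reciprocity law (Theorem \ref{thm:reciprocity}) for regulators made of power
residue symbols, in the spirit of Gross \cite{Gross}.

The proof of this law is topological. The group generated by $\GL_p(K)$ and the
scalar $\sqrt[p]{a}$ has exactly two conjugacy classes of subgroups of order $p$.
Their centralizers are essentially $K(\sqrt[p]{a})^{\times}$ and
$K^{\times} \times K(\zeta)^{\times}$. They give two singular strata in an
arithmetic quotient, and the reciprocity law says that the residues of a certain
cohomology class along these strata add up to zero.

The idea of reaching class numbers through elements of order $p$ in arithmetic
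groups goes back to Brown \cite{Brown74}. Smith theory has been applied to such
groups by Treumann and Venkatesh \cite{TV}. The action of $\sqrt[p]{a}$ is analogous
to that of a torsion line bundle on a moduli space of vector bundles, as studied by
Narasimhan and Ramanan \cite{NR}. Our cohomology classes are variants of Quillen's
classes for finite general linear groups \cite{Quillen}, and we remove the
$p$-parts of class groups by auxiliary primes, as in Kolyvagin's method
\cite{Kolyvagin}.

These results fall well short of the ETNC in general. They give no new case of
Stark's rationality conjecture, and we do not know how to remove hypotheses (i)
and (ii).

\subsection*{Notation and conventions}
The cohomology of spaces and discrete groups has coefficients in $\F_p$. For a
place $w$ we write $|\cdot|_w$ for the normalized absolute value. We fix an
isomorphism $\C \simeq \C_p$. If $B$ is a $\Z_p[G]$-module and $V$ is a
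$\Z_p[G]$-lattice, we put $B(V) := (B \otimes_{\Z_p} V)^G$, and we use the same
notation for homomorphisms.

\section{The conjecture}

\subsection{General notation}
Let $p$ be an odd prime and let $K$ be a number field with $r_1$ real and $r_2$
complex places. Let $a \in K^{\times}$ and $\alpha^p = a$. We put $M = K(\zeta)$ and
$L = M(\alpha)$ and assume that $[L:K] = p(p-1)$. Then $G = P \rtimes \Delta$, where
$P = \Gal(L/M)$ and $\Delta = \Gal(L/K(\alpha))$. Let $\omega$ be the Teichm\"uller
character of $\Delta$. For each place $v$ of $K$ we choose a place $w$ of $L$ above
it, with decomposition group $G_w$. For archimedean $v$ we arrange that
$G_w \subseteq \Delta$, so that $\alpha \in K_v$.

For $b \in \{a,1\}$ let $E_b = K[t]/(t^p-b)$ and let $t_b$ be the class of $t$.
Thus $E_a \simeq K(\alpha)$ and $E_1 \simeq K \times M$. We number the $K$-algebra
homomorphisms $E_b \to L$ by $i \in \F_p$, writing them as $u \mapsto u(i)$, where
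\[
t_a(i) = \zeta^i \alpha, \qquad t_1(i) = \zeta^i.
\]
Let $V_b$ be the $\Z_p[G]$-lattice of $\Z_p$-valued functions on the set of these
homomorphisms. Both $V_a$ and $V_1$ consist of the functions on $\F_p$, and $\Delta$
acts on them in the same way. The group $P$ acts by translations on $V_a$ and
trivially on $V_1$. Their characters are $1 + \psi$ and
$1 + \sum_{j=0}^{p-2} \omega^j$, where $\psi$ is the irreducible character of $G$ of
degree $p-1$.

\begin{lemma} \label{lem:det}
Let $B$ be a finitely generated projective $\Z_p[G]$-module, $R$ a commutative
$\F_p$-algebra and $h$ an $R[G]$-endomorphism of $R \otimes B$. Then
$\det h(V_a) = \det h(V_1)$.
\end{lemma}

\begin{proof}
The normal $p$-subgroup $P$ acts trivially on all simple $\F_p[G]$-modules. Hence
$V_a/p$ and $V_1/p$ have the same composition factors. The functor
$V \mapsto (R \otimes B \otimes V)^G$ is exact on $\F_p[G]$-modules, and the claim
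follows.
\end{proof}

\subsection{The equivariant Tamagawa number conjecture}
We recall what we need about the elements $T\Omega$ of \cite[\S 2]{Burns01}. They are
compatible with restriction to subgroups and passage to quotients, and they vanish
for trivial extensions by the class number formula. For a subgroup $H$ of $G$ let
$\pi_H: K_0(\Z[G],\R) \to K_0(\Z,\R)$ be induced by $B \mapsto B^H$. Then
\begin{equation} \label{eqn:cnf}
\pi_H(T\Omega(L/K)) = 0,
\end{equation}
and the same holds for every Galois extension.

The reduced norm identifies $K_0(\Z_p[G],\C_p)$ with the quotient of
$\prod_{\chi} \C_p^{\times}$ by the image of $K_1(\Z_p[G])$, where $\chi$ runs over
the irreducible characters. Let $x = (x_{\chi})$ represent the image of
$T\Omega(L/K)$, and extend it multiplicatively to a function $V \mapsto x(V)$ on
representations.

Let $S$ be a finite set of places of $K$ that contains the archimedean and the
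ramified places and for which the $S$-class group of $L$ is trivial. Put
$U = \cO_{L,S}^{\times} \otimes \Z_p$. Let $X$ be the $\Z_p$-module of divisors of
degree zero supported on the places of $L$ above $S$, and let
$\lambda: \C_p \otimes U \to \C_p \otimes X$ be induced by
$u \mapsto -\sum_w \log|u|_w \, w$. By definition, $T\Omega(L/K)$ compares the leading
terms $L_S^{\ast}(0,\chi)$ with the Euler characteristic of Tate's perfect complex,
which has cohomology $U$ and $X$ and is trivialized by $\lambda$.

Suppose that $X$ is projective. Then this complex splits, and $U$ has a projective
resolution $0 \to J \to \widetilde U \to U \to 0$. Choose a $\C_p[G]$-linear retraction
$\varrho: \C_p \otimes \widetilde U \to \C_p \otimes J$. Projective $\Z_p[G]$-modules are
determined by their characters, so there is an isomorphism
$f: \widetilde U \to X \oplus J$. In this case we may take
\begin{equation} \label{eqn:x}
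x(V) = \det\big(((\lambda,\varrho) \circ f^{-1})(V)\big) \big/ L_S^{\ast}(0,V)
\end{equation}
for self-dual $V$. Other conventions replace $x$ by $x^{-1}$ or $\lambda$ by $-\lambda$.
Neither change affects what follows.

\subsection{A congruence}
By Lemma \ref{lem:det} the class
\[
\delta(L/K) := x(V_a)/x(V_1) \in \C_p^{\times}/(1+p\Z_p)
\]
does not depend on the representative $x$.

\begin{prop} \label{prop:criterion}
We have $\delta(L/K) \in \F_p^{\times}$. If $\delta(L/K) = 1$, then
$T\Omega(L/K) = \Ind_{\Delta}^G T\Omega(M/K)$.
\end{prop}

\begin{proof}
Put $y = T\Omega(L/K) - \Ind_{\Delta}^G T\Omega(M/K)$. Then $y$ maps to zero in
$K_0(\Z[G/P],\R)$. Since $G$ has two double cosets modulo $\Delta$, we have
$\pi_{\Delta} \circ \Ind_{\Delta}^G = \pi_{\Delta} + \pi_1$. So $\pi_{\Delta}(y) = 0$ by
\eqref{eqn:cnf}.

Now $\Q[G] \simeq \Q[G/P] \times M_{p-1}(\Q)$, and on the second factor $\pi_{\Delta}$ is
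given by Morita equivalence. It follows that $y$ lies in
$K_0(\Z[G],\Q) = \bigoplus_{\ell} K_0(\Z_{\ell}[G],\Q_{\ell})$. For $\ell \neq p$ the
character $\psi$ has defect zero, so that
$\Z_{\ell}[G] \simeq \Z_{\ell}[G/P] \times M_{p-1}(\Z_{\ell})$. The same argument then gives
$y_{\ell} = 0$.

The component $y_p$ has a representative that is $1$ at the linear characters and
some $z \in \Z_p^{\times}$ at $\psi$. An element induced from $\Delta$ takes the same
value on $V_a$ and $V_1$, so $\delta(L/K)$ is the class of $z$. Let $e_P$ and
$e_{\Delta}$ be the idempotents attached to $P$ and $\Delta$. If $z \equiv 1 \bmod p$,
our representative is the reduced norm of the unit $1 + (z-1)(1-e_P)e_{\Delta}$ of
$\Z_p[G]$. Hence $y_p = 0$.
\end{proof}

\begin{lemma} \label{lem:basechange}
If $K'/K$ is cyclic of degree $p$, then $\delta(LK'/K') = \delta(L/K)$.
\end{lemma}

\begin{proof}
Put $H = \Gal(K'/K)$. As $G$ has no quotient of order $p$, we have
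$\Gal(LK'/K) = G \times H$. If $x$ represents $T\Omega(LK'/K)$, then the quotient of
the two invariants is $\prod_{\chi \neq 1} x(V_a \otimes \chi)/x(V_1 \otimes \chi)$, where
$\chi$ runs over characters of $H$. It therefore suffices to show the following for
$F \in \{K, M, K(\alpha)\}$: if $(z_{\chi})$ represents $T\Omega(FK'/F)$, then
$\prod_{\chi \neq 1} z_{\chi} \in 1+p\Z_p$.

The image of $T\Omega(FK'/F)$ in $K_0(\Z[\zeta],\R)$ is given by a fractional ideal
$I$ of $\Z[\zeta]$, which we may take prime to $p$, and an element
$c \in (\R \otimes \Z[\zeta])^{\times}$. The product in question is $N(c)$ times the
norm of a unit of $\Z_p[\zeta]$. By \eqref{eqn:cnf} the underlying element of
$K_0(\Z,\R)$ vanishes, so $|N(c)| = N(I)^{\pm 1}$. Finally, $N(c)$ is positive, and the
norms of $I$ and of all units of $\Z_p[\zeta]$ are congruent to $1$ modulo $p$.
\end{proof}

\section{Tame regulators} \label{sec:regulators}

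In this section and the next we assume that hypothesis (i) of Theorem
\ref{thm:main} holds and that $L/K$ is unramified at all finite places not above
$p$. We write $\mathfrak p$ for the $p$-adic place of $K$. Then
$a\cO_K[1/p] = \mathfrak a^p$ for a fractional ideal $\mathfrak a$.

\subsection{A reciprocity law} \label{subsec:law}
We call a place $v \nmid p$ of $K$ \emph{auxiliary} if $N(v)$ is a prime number, $a$ is
a unit at $v$ and $v$ splits completely in $L$. Then $L_w = K_v$ and
$N(v) \equiv 1 \bmod p$. We choose a lift $\phi_w$ of Frobenius and define
$\ell_w: K_v^{\times} \to \F_p$ by
\[
\phi_w(\sqrt[p]{y}) = \zeta^{\ell_w(y)} \sqrt[p]{y}.
\]
We also fix an element $\tau$ of the absolute Galois group of $M$ with
$\tau(\alpha) = \zeta\alpha$, and define $\ell_{\tau}: M^{\times} \to \F_p$ by the same
formula. Note that $\ell_w(a) = 0$ and $\ell_{\tau}(a) = 1$.

For $u \in E_b^{\times}$ we write $\ell_w(u)$ for the function $i \mapsto \ell_w(u(i))$ on
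$\F_p$. We define $\ord_w(u)$, and $\ell_{\tau}(u)$ if $b=1$, in the same way. For a
function $g$ on $\F_p$ and $1 \leq k \leq p$ put
\[
\sigma_k(g) = \sum_{i \in \F_p} i^{k-1} g(i), \qquad \text{where } 0^0 = 1.
\]

For $0 \leq j \leq p-2$ let $n_j$ be the dimension of the $\omega^j$-eigenspace of
$\cO_M[1/p]^{\times}/p$. Thus $n_j = r_1+r_2$ for even $j$, $n_1 = r_2+1$, and
$n_j = r_2$ for odd $j>1$. Let $Q$ and $Q'$ be disjoint finite sets of auxiliary
places. Suppose that each $v \in Q'$ has been assigned a \emph{type} $j$, in such a way
that $n_0 - 1$ places have type $0$ and $n_j$ places have type $j$ for $j \geq 1$.
Consider the following homomorphisms $E_b^{\times} \to \F_p$:
\begin{itemize}
\item $\sigma_{p-j} \circ \ell_w$ for each $v \in Q'$ of type $j \geq 1$;
\item $\sigma_1 \circ \ell_w$ and $\sigma_p \circ \ell_w$ for each $v \in Q'$ of type $0$;
\item $\ell_{\tau} \circ N_{E_b/K}$.
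\end{itemize}
Their number is $r := pr_2 + \frac{p+1}{2} r_1$, which is the number of archimedean
places of $E_b$. We call them $\varphi_1, \dots, \varphi_r$. We say that
$\sigma_k \circ \ell_w$ has weight $k$ and that the last homomorphism has weight $1$.
The weights $k_1, \dots, k_r$ then satisfy
\begin{equation} \label{eqn:degree}
\sum_{l=1}^r (2k_l-1) = D-2, \qquad \text{where } D := p^2 r_2 + \tfrac{p(p+1)}{2} r_1.
\end{equation}
Indeed, the sum would be $D$ if each odd weight occurred $r_1+r_2$ times and each even
weight $r_2$ times. We have one extra weight $p-1$ and one missing weight $p$.

The places of $E_b$ above an archimedean or auxiliary place $v$ correspond to the
$G_w$-orbits on $\F_p$, and so are numbered independently of $b$. All orderings below
are chosen to be the same for $b = a$ and $b=1$.

For $\bi = (i_v) \in \F_p^Q$ let $\cO_{b,\bi} \subset E_b$ be the ring of elements that
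are integral away from $p$ and from the places $(v,i_v)$, $v \in Q$. Let $h_{b,\bi}$ be
its class number. Put $n = |Q|+r$. Each factor of $E_b$ has only one $p$-adic place.
Hence the functions $-\log|u(i)|_w$ at the places $(v,i_v)$ and at the archimedean
places embed $\cO_{b,\bi}^{\times}$ modulo torsion as a lattice in
$\R^Q \times \R^r = \R^n$. Let $u_1, \dots, u_n$ be a positively oriented basis, and put
\[
\Phi_{\bi}(u) = \big( (\ell_w(u(i_v)))_{v \in Q}, \varphi_1(u), \dots, \varphi_r(u) \big)
\in \F_p^n.
\]
We define regulators in $\F_p$ by
\[
R_{a,\bi} = \det \Phi_{\bi}(u_1, \dots, u_n), \qquad
R_{1,\bi} = \det (\Phi_{\bi}, \sigma_p \circ \ell_{\tau})(u_1, \dots, u_n, t_1),
\]
where the matrices are formed by evaluating the homomorphisms at the listed
elements. Finally, we put
\[
d_b = \sum_{\bi \in \F_p^Q} h_{b,\bi} R_{b,\bi} \in \F_p,
\]
and we let $m_b$ be the number of roots of unity of order prime to $p$ in $E_b$.

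\begin{theorem} \label{thm:reciprocity}
We have $d_a/m_a + d_1/m_1 = 0$ in $\F_p$.
\end{theorem}

The proof is given in \S \ref{sec:proofs}.

\subsection{The relation to the equivariant Tamagawa number conjecture}
\label{subsec:relation}

\begin{prop} \label{prop:relation}
We have $\delta(L/K) \cdot d_a/m_a + d_1/m_1 = 0$.
\end{prop}

\begin{proof}
Choose a finite set $\Sigma \supseteq Q$ of auxiliary places, disjoint from $Q'$, with
the following property. If $S$ consists of $\Sigma$, $\mathfrak p$ and the archimedean
places, then the $S$-class group of $L$ is trivial. As $\mathfrak p$ does not split, the
norm maps on $S$-class groups are surjective, so the same holds for all intermediate
fields. Omitting the $p$-adic coordinate gives
\[
X \simeq \bigoplus_{v \in S \setminus \{\mathfrak p\}} \Z_p[G/G_w].
\]
This module is induced from $\Delta$ and hence projective. Thus $U$ is cohomologically
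trivial.

\emph{A resolution of $U$.}
Let $\cG$ be the Galois group over $K$ of the maximal pro-$p$ extension of $M$
unramified outside $S$, and lift $\Delta$ to a subgroup of $\cG$. For a
$\Z_p[G]$-lattice $V$ let $Z^1(V)$ be the module of continuous cocycles
$\cG \to V(1)$ that vanish on $\Delta$. There is an exact sequence
\[
0 \longrightarrow V(1)^{\Delta} \stackrel{\partial}{\longrightarrow} Z^1(V)
\longrightarrow H^1(\cG, V(1)) \longrightarrow 0.
\]
Take $V = \Z_p[G]$, with its second $G$-action. By Shapiro's lemma and Kummer theory
we obtain an exact sequence $0 \to J \to \widetilde U \to U \to 0$ with
$J(V) = V(1)^{\Delta}$ and $\widetilde U(V) = Z^1(V)$ for all $V$. The module $J$ is induced
from $\Delta$. The module $\widetilde U$ is torsion-free and cohomologically trivial,
and hence projective.

Fix a generator of $\Z_p(1)$ that lifts $\zeta$. Then $J(V_b)$ is generated by the
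Teichm\"uller lift $e: \F_p \to \Z_p$. Put $e_a = \partial e \in Z^1(V_a)$ and
$e_1 = \partial e/p \in Z^1(V_1)$. The latter is a Kummer cocycle of $t_1$. The group
$H^1(\cG,V_b(1)) = \cO_{E_b,S}^{\times} \otimes \Z_p$ is torsion-free for $b=a$, and its
torsion subgroup is generated by $t_1$ for $b=1$. So we obtain a basis of $Z^1(V_b)$ by
lifting a positively oriented system of fundamental $S$-units of $E_b$ and appending
$e_b$. In $(X \oplus J)(V_b)$ we use the basis given by the places and by $e$. Let $f_b$
be the determinant of $f(V_b)$ in these bases.

Write $R_F$ for the $S$-regulator of $F$. The determinant of $(\lambda,\varrho)(V_b)$
is $2^{r_1} R_{K(\alpha)}$ for $b=a$ and $2^{r_1} R_K R_M/p$ for $b=1$. The factor
$2^{r_1}$ comes from the real places of $E_b$, which become complex in $L$. By the class
number formula the leading terms $L_S^{\ast}(0,V_b)$ are $-R_{K(\alpha)}/m_a$ and
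$R_K R_M/(pm_1)$, respectively. Hence \eqref{eqn:x} gives
\begin{equation} \label{eqn:delta}
\delta(L/K) = - \frac{m_a f_1}{m_1 f_a}.
\end{equation}

\emph{An equivariant regulator.}
Let $\varepsilon_v$ be an indeterminate for $v \in Q$ and put $\varepsilon_v = 0$ for
$v \in \Sigma \setminus Q$. Write $\overline V = V/p$, and let $\overline V_j$ be its
largest quotient on which $\Delta$ acts by $\omega^{-j}$. To $c \in Z^1(V)$ we attach
\begin{itemize}
\item $\ord_w(c) + \varepsilon_v c(\phi_w) \in \overline V[\varepsilon]$ for each
$v \in \Sigma$, where $\ord_w(c)$ is the valuation of the class of $c$ in
$H^1(K_v, \overline V(1)) = K_v^{\times} \otimes \overline V$;
\item the image of $c(\phi_w)$ in $\overline V_j$ for each $v \in Q'$ of type $j$;
\item the image of $c(\tau)$ in $\overline V_0$.
\end{itemize}
This is natural in $V$. It therefore comes from a $G$-homomorphism
$\Phi: \widetilde U \to T[\varepsilon]$, where $T$ is an $\F_p[G]$-module induced from
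$\Delta$. Both $T(\omega^{-j})$ and $(X \oplus J)(\omega^{-j})$ have rank $|\Sigma|+n_j$, so
there is an isomorphism $T \simeq (X \oplus J)/p$ induced from $\Delta$. Its matrix is the
same on $V_a$ and on $V_1$. Here we use the coordinate $\sigma_{p-j}$ on
$(\overline V_b)_j$ for $j \geq 1$, and the coordinates $\sigma_1, \sigma_p$ on
$(\overline V_b)_0$.

By Lemma \ref{lem:det}, applied to $\Phi \circ f^{-1}$, the polynomial
$\det \Phi(V_b)/f_b$ does not depend on $b$. In view of \eqref{eqn:delta} it remains to
show that
\begin{equation} \label{eqn:coefficient}
d_b \text{ is the coefficient of } \prod\nolimits_{v \in Q} \varepsilon_v
\text{ in } \det \Phi(V_b).
\end{equation}

The rows of $\Phi(V_b)$ are $\ord_w + \varepsilon_v \ell_w$ at the places $(v,i)$ above
$\Sigma$, then $\varphi_1, \dots, \varphi_r$, and lastly $c \mapsto \sigma_p(c(\tau))$. The
coefficient in question is a sum over $\bi \in \F_p^Q$ of determinants in which the row
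$(v,i_v)$ is $\ell_w$ and the other rows above $\Sigma$ are valuations. These valuations
define a map on $\cO_{E_b,S}^{\times}$ with kernel $\cO_{b,\bi}^{\times}$ and cokernel of
order $h_{b,\bi}$. In a basis adapted to this kernel, our matrix and the real regulator
matrix are both block triangular, with the same block of valuations up to positive
factors. So the term for $\bi$ is $h_{b,\bi}$ times the determinant of the remaining
rows on $(u_1, \dots, u_n, e_b)$.

For $b=1$ this determinant is $R_{1,\bi}$. For $b=a$ all rows but the last vanish on
$e_a$. Moreover, $e_a(\tau) \equiv \tau e - e$ is the constant function $-1$ modulo $p$, so
$\sigma_p(e_a(\tau)) = 1$. The determinant is therefore $R_{a,\bi}$.
\end{proof}

\subsection{The choice of auxiliary places}

\begin{prop} \label{prop:nonvanishing}
If $p \geq 5$, then $Q$ and $Q'$ can be chosen such that $d_1 \neq 0$.
\end{prop}

\begin{proof}
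Let $\cH \subseteq M^{\times}/p$ consist of the classes whose valuations away from $p$
are divisible by $p$. Let $\cC$ be the class group of $\cO_M[1/p]$ modulo $p$. We denote
their $\omega^j$-eigenspaces by $\cH_j$ and $\cC_j$, with $j$ read modulo $p-1$. Then
$a \in \cH_0$ and $\dim \cH_j = n_j + \dim \cC_j$. Kummer theory gives
\[
\cM := \Gal(M(\sqrt[p]{\cH})/L) = \Hom(\cH/\langle a \rangle, \F_p) = \bigoplus_j \cM^j,
\]
where $\cM^j$ consists of the homomorphisms that factor through $\cH_j$. The group
$\Delta$ acts on $\cM^j$ by $\omega^{1-j}$. Class field theory gives a map
$\cl: \cM \to \cC$. It is surjective because the $p$-adic place does not split in $L/M$.
So it maps $\cM^{1-j}$ onto $\cC_j$.

By Chebotarev's theorem each element of $\cM$ is the restriction of $\ell_w$ for
infinitely many auxiliary $v$ and suitable $w$. In this case $\cl(\ell_w)$ is the class
of the prime of $M$ below $w$.

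Choose $Q'$ such that, for each $j$, the $\ell_w$ for $v$ of type $j$ are linearly
independent elements of $\cM^j$. Let $\cK_j \subseteq \cH_j$ be their common kernel,
intersected with the kernel of $\ell_{\tau}$ if $j = 0$. Then $\dim \cK_j = \dim \cC_j$.
Since $a \notin \cK_0$, the restriction map $\cM^j \to \Hom(\cK_j,\F_p)$ is surjective for
every $j$. For $g \in \cM$ define
\[
B_j(g): \cK_j \longrightarrow \cC_j, \qquad y \mapsto g(y) \, \cl(g)_j.
\]

The determinant of $\Phi(V_1)$ is the product of the determinants of the
$\Phi(\omega^{-j})$, where $j=0$ occurs twice. There is an exact sequence
\[
0 \to \cH_j \to (\cO_{M,S}^{\times}/p)_j \to \F_p^{\Sigma} \to \cC_j \to 0.
\]
It shows that $\Phi(\omega^{-j})$ has kernel $\cK_j$ and cokernel $\cC_j$ modulo $p$ at
$\varepsilon = 0$. Up to a non-zero constant, its determinant is therefore
$\det(\sum_{v \in Q} \varepsilon_v B_j(\ell_w))$ plus terms of degree greater than
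$\dim \cC_j$.

Choose a basis of each $\cM^j$. Let $\mathcal E$ be the set of all sums $g'+g''$ of a
basis vector of some $\cM^j$ and a basis vector of $\cM^{1-j}$; note that
$j \not\equiv 1-j$, as $p-1$ is even. For such a sum, $B_j$ is the map
$y \mapsto g'(y)\cl(g'')$, the map $B_{1-j}$ is $y \mapsto g''(y) \cl(g')$, and all other
components vanish. In particular, the $B_j(g)$ with $g \in \mathcal E$ span
$\Hom(\cK_j,\cC_j)$. Hence the homogeneous polynomial
\[
\det\Big(\sum_{g \in \mathcal E} T_g B_0(g)\Big)^2 \;
\prod_{j \neq 0} \det\Big(\sum_{g \in \mathcal E} T_g B_j(g)\Big)
\]
is non-zero. Each $B_j(g)$ has rank at most one, so this polynomial has degree at most
$3$ in each $T_g$.

Pick a monomial $\prod_g T_g^{n_g}$ with non-zero coefficient. Let $Q$ consist of $n_g$
auxiliary places with $\ell_w = g$ for each $g \in \mathcal E$, chosen outside $Q'$. By
\eqref{eqn:coefficient}, $d_1$ is a non-zero multiple of $\prod_g n_g!$. This is non-zero
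because $n_g \leq 3 < p$.
\end{proof}

\section{Arithmetic groups}

\subsection{Elements of order $p$}
Let $\Gamma$ be the subgroup of $\GL_p(K(\alpha))$ generated by $\GL_p(K)$ and the scalar
$\alpha$. Define $\nu: \Gamma \to \F_p$ by $\nu(g\alpha^j) = j$ for $g \in \GL_p(K)$. A
choice of $K$-basis embeds $E_b^{\times}$ in $\GL_p(K)$. We put
\[
s_a = t_a \alpha^{-1}, \qquad s_1 = t_1, \qquad A_b = \langle s_b \rangle, \qquad
C_b = E_b^{\times} \alpha^{\Z}.
\]
An element $\gamma = u\alpha^j$ of $C_b$ has eigenvalues $\gamma(i) := u(i)\alpha^j$. In
particular, $s_b(i) = \zeta^i$ for both values of $b$.

\begin{lemma} \label{lem:torsion}
Each non-trivial finite $p$-subgroup of $\Gamma$ is conjugate to exactly one of $A_a$ and
$A_1$. The centralizer of $A_b$ is $C_b$, and its torsion subgroup has order $pm_b$. The
index of $C_b$ in the normalizer of $A_b$ is $1$ for $b = a$ and $p-1$ for $b=1$.
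\end{lemma}

\begin{proof}
If $\nu$ is non-zero on a subgroup of order $p$, then this subgroup has a generator
$g\alpha^{-1}$ with $g \in \GL_p(K)$ and $g^p = a$. Otherwise it has a generator
$g \in \GL_p(K)$. Both $t^p-a$ and $(t^p-1)/(t-1)$ are irreducible over $K$, so $g$ is
conjugate to $t_a$ or to $t_1$, respectively. In particular, all generators of $A_1$ are
conjugate, whereas $\nu$ distinguishes the generators of $A_a$.

The centralizer of $t_b$ in $\GL_p(K)$ is $E_b^{\times}$. We have
$C_a = E_a^{\times} \times A_a$, and $E_a^{\times}$ has no $p$-torsion. A torsion element
$\gamma$ of $C_1$ lies in $E_1^{\times}$, since the root of unity $\gamma(0) \in K(\alpha)$
lies in $K$. By hypothesis (i) the $p$-primary torsion of $E_1^{\times}$ is $A_1$. Finally,
a non-trivial finite $p$-subgroup centralizes an element of order $p$, and so has order
$p$.
\end{proof}

\subsection{A space with a trace} \label{subsec:space}
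We let $\Gamma$ act on a product of four kinds of spaces.

(a) Let $\cX$ be the product over all $v \mid \infty$ of the spaces of euclidean or
hermitian norms on $K_v^p$. It has dimension $D$, and we orient it. The group
$\prod_{v \mid \infty} \GL_p(K_v)$ preserves the orientation, because $\det^{p+1} > 0$ at
the real places. The space $\cX$ is the product of $\R^{r_1+r_2}$ and the symmetric space
of $\mathrm{PGL}_p$ over $K$. Let $\overline{\cX}$ be obtained by replacing the second
factor by its Borel--Serre bordification \cite{BS73}. We let $\alpha$ act through its
images in the $K_v^{\times}$.

(b) Let $\cB$ be the Bruhat--Tits building of $\mathrm{PGL}_p(K_{\mathfrak p})$, that is, the
space of norms on $K_{\mathfrak p}^p$ up to scaling. We let $\alpha$ act trivially.

(c) For $v \in Q$ let $H_v = K_v^{\times} \times \GL_{p-1}(\cO_v) \subset \GL_p(K_v)$ act on
$\R$ by translation by the valuation of the first entry. Put
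\[
Z_v = \GL_p(K_v) \times^{H_v} \R, \qquad \cD_v = \GL_p(K_v)/H_v.
\]
Thus $Z_v$ is a bundle of oriented lines over the totally disconnected space $\cD_v$. A
point of $\cD_v$ consists of a line in $K_v^p$, a complementary hyperplane and a lattice
in this hyperplane. We let $\alpha$ act through $L \subset L_w = K_v$.

(d) Let $\cL$ be the discrete set of families of lattices $\Lambda_v \subset K_v^p$, almost
all standard, indexed by the finite places $v \notin Q \cup \{\mathfrak p\}$. We let
$\alpha$ act as multiplication by $\mathfrak a$.

Put
\[
Z = \Big(\prod_{v \in Q} Z_v\Big) \times \overline{\cX} \times \cB \times \cL,
\qquad d = |Q| + D.
\]
We use the following results of Borel and Serre \cite{BS73, BS76}. An $S$-arithmetic
subgroup of $\mathrm{PGL}_p(K)$ acts properly and cocompactly on the product of the
bordification and the buildings at the finite places in $S$. Moreover,
$H_c^{\ast}(\overline{\cX})$ is concentrated in degree $D-(p-1)$ and $H_c^{\ast}(\cB)$ in
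degree $p-1$.

Now $\GL_p(K_v)$ acts properly and cocompactly on $Z_v$, and $\cO_K[1/p]^{\times}$ does so
on $\R^{r_1+r_2}$. Together with the finiteness of class numbers, this shows that
$\Gamma$ acts properly and cocompactly on $Z$. The K\"unneth formula shows that
$H_c^{\ast}(Z)$ is concentrated in degree $d$.

We next construct a $\Gamma$-invariant linear form $\tr: H_c^d(Z) \to \F_p$. The boundary
$\partial\overline{\cX}$ is covered by the closed faces attached to the non-zero proper
subspaces of $K^p$. Their non-empty intersections are contractible, and the nerve of this
cover is the Tits building $\mathcal T$ of $K^p$ \cite[\S 8]{BS73}. Let
$\theta: \partial\overline{\cX} \to \mathcal T$ be a nerve map, that is, a continuous map
sending each of these faces into the open star of its vertex. Such maps are obtained from
partitions of unity, they can be chosen equivariant for any finite subgroup of $\Gamma$,
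and any two are homotopic.

View $\mathcal T$ inside the building at infinity of $\cB$ and choose a point $o \in \cB$.
Let $\cX^+ = \overline{\cX} \cup (\partial\overline{\cX} \times [0,\infty))$. This is an
oriented manifold of dimension $D$ without boundary. Define a proper map
\[
F: \cX^+ \longrightarrow \overline{\cX} \times \cB
\]
as follows. It sends $z \in \overline{\cX}$ to $(z,o)$. It sends $(z,s)$ in the collar to
$(z,o')$, where $o'$ is the point at distance $s$ from $o$ on the ray towards $\theta(z)$.
The proper homotopy class of $F$ does not depend on $\theta$ or $o$. Hence the linear form
$\int_{\cX^+} F^{\ast}$ on $H_c^D(\overline{\cX} \times \cB)$ is $\Gamma$-invariant.

For $v \in Q$ put $q = N(v)$. As $H_v$ is unimodular, $\cD_v$ has an invariant measure. We
normalize it such that the orbits of open pro-$q$ subgroups have mass in $q^{\Z}$. Since
$q \equiv 1 \bmod p$, it reduces to an $\F_p$-valued measure for which all these orbits have
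mass $1$. This is a linear form on $H_c^1(Z_v) = H_c^0(\cD_v)$. On $\cL$ we use the counting
measure. We define $\tr$ to be the product of all these linear forms.

\subsection{Fixed points} \label{subsec:fixed}
Let $A = A_b$. The space $\cX^A$ is a principal homogeneous space under the quotient
$\R^r$ of $(E_b \otimes \R)^{\times}$ by its maximal compact subgroup. For $b=a$ no non-zero
proper subspace of $K^p$ is stable under $A$, so $\overline{\cX}^A = \cX^A$. For $b=1$ there
are two such subspaces, the line $K$ and the hyperplane $M$ in $E_1$, and they are not
incident. In this case $\overline{\cX}^A \simeq [-\infty,\infty] \times \R^{r-1}$, with one
end in each of the two corresponding faces. The set $\cB^A$ is non-empty and convex.

At a finite place $v \neq \mathfrak p$, the element $s_b$ acts on lattices as a unit that
generates the maximal order of $E_b \otimes_K K_v$. So the fixed lattices are the fractional
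ideals. A fixed point in $\cD_v$ consists of one of the $p$ eigenlines of $s_b$, say the
$i_v$-th, and a lattice in each of the other eigenlines. The whole fibre of $Z_v$ above it
is fixed.

The components $W$ of $Z^A$ therefore correspond to the pairs consisting of an element
$\bi \in \F_p^Q$ and a fractional ideal of $\cO_{b,\bi}$. Each component is homeomorphic to
$\R^Q \times \overline{\cX}^A \times \cB^A$ and so is contractible. Let $C_W$ be its
stabilizer in $C_b$. It acts properly and cocompactly on $W$, it contains the torsion
subgroup of $C_b$, and $C_W \cap E_b^{\times} = \cO_{b,\bi}^{\times}$.

Choose coordinates on $\R^Q \times \cX^A \simeq \R^n$ in which $\gamma \in C_W$ acts as
translation by the vector with entries $-\log|\gamma(i)|_w$, as in \S \ref{subsec:law}. Then
$C_W$ modulo torsion is a lattice in $\R^n$. Let
\[
\mathrm{vol}_W \in \textstyle\bigwedge^{n+1} \Hom(C_W,\F_p) \subseteq H^{n+1}(C_W)
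\]
be the element with value $1$ on $(\gamma_1, \dots, \gamma_n, s_b)$ for each positively
oriented basis $\gamma_1, \dots, \gamma_n$. Let $\beta \in H^2(C_W)$ be the first Chern
class modulo $p$ of a character $C_W \to \C^{\times}$ that sends $s_b$ to
$\exp(2\pi\sqrt{-1}/p)$. It does not depend on the character, because characters that are
trivial on the torsion subgroup can be deformed to the trivial character.

\subsection{A residue theorem}
For a subgroup $\Gamma'$ of $\Gamma$ and a locally closed $\Gamma'$-stable subset $Y$ of $Z$,
we write $H^{\ast}_{\Gamma'}(Y)$ for equivariant sheaf cohomology with supports that are
compact modulo $\Gamma'$. These groups have long exact sequences for closed subsets. They
also have transfer maps $\cores$ from arbitrary subgroups, given by summation along the
fibres of a covering. For a component $W$ as above we have
$H^{\ast}_{C_W}(W) = H^{\ast}(C_W)$. Put $k = (D-r)/2-1$, so that $d-1 = 2k+n+1$.

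\begin{prop} \label{prop:residue}
Let $\xi \in H^{d-1}_{\Gamma}(Z)$. Suppose that for $b \in \{a,1\}$ and each component $W$ of
$Z^{A_b}$, the restriction of $\xi$ to $H^{d-1}(C_W)$ is $c_W \, \mathrm{vol}_W \, \beta^k$ for
some $c_W \in \F_p$. Then
\[
\frac{1}{m_a} \sum_{W \in \pi_0(Z^{A_a})/C_a} c_W \; + \;
\frac{1}{m_1} \sum_{W \in \pi_0(Z^{A_1})/C_1} c_W = 0.
\]
\end{prop}

\begin{proof}
\emph{Step 1: residues.}
Let $Z^s$ be the closed set of points whose stabilizer in $\Gamma$ has order divisible by
$p$, and let $Z^f$ be its complement. We have $\dim Z^s \leq n+p-1 \leq d-2$. Hence
$H_c^i(Z^f) = H_c^i(Z)$ for $i \geq d$.

Let $\Gamma'$ be a subgroup of $\Gamma$. It acts on $Z^f$ with stabilizers of order prime to
$p$, and $d$ is the top degree of $H_c^{\ast}(Z^f)$. So the transfer identifies
$H^d_{\Gamma'}(Z^f)$ with the coinvariants $H_c^d(Z)_{\Gamma'}$. We define
\[
\Res_{\Gamma'}: H^{d-1}_{\Gamma'}(Z^s) \longrightarrow H^d_{\Gamma'}(Z^f)
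\stackrel{\tr}{\longrightarrow} \F_p,
\]
where the first arrow is the connecting homomorphism. These maps commute with transfer,
and $\Res_{\Gamma}(\xi|_{Z^s}) = 0$ by exactness.

\emph{Step 2: reduction to the groups $A_b$.}
The group $A_b$ acts freely on $Z^s \setminus Z^{A_b}$, which has dimension at most $d-2$.
Hence $H^{d-1}_{A_b}(Z^s) = H^{d-1}_{A_b}(Z^{A_b})$.

Let $N_b$ be the normalizer of $A_b$. As in \cite[Chapter X, \S 7]{Brown82}, restriction
gives an isomorphism
\begin{equation} \label{eqn:strata}
H^{\ast}_{\Gamma}(Z^s) \simeq H^{\ast}_{N_a}(Z^{A_a}) \oplus H^{\ast}_{N_1}(Z^{A_1}).
\end{equation}
Indeed, the underlying map of orbit spaces is a homeomorphism by Lemma \ref{lem:torsion}
and Sylow's theorem. On stalks it is the restriction from a finite group with Sylow
subgroup of order $p$ to the normalizer of that subgroup, which is an isomorphism by
Swan's theorem \cite{Swan}. The right-hand side of \eqref{eqn:strata} injects into the sum
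of the $H^{\ast}_{C_b}(Z^{A_b})$, since $[N_b:C_b]$ is prime to $p$.

In Step 4 we give a $C_W$-equivariant map $\Pi: W \to \R^n$ for each $W$. It is proper,
since both actions are proper and cocompact. Let $o_W \in H_c^n(W)$ be the pull-back of the
orientation class. Let $\eta \in H^{2k+1}(A_b)$ be the product of $\beta^k$ and the
homomorphism $s_b \mapsto 1$. Write $C_W$ as the product of a lattice, $A_b$ and a group of
order $m_b$. Transfer to the lattice turns $o_W$ into its fundamental cocycle, and transfer
to the last factor multiplies by $m_b$. So the transfer of $o_W \eta$ from $A_b$ to $C_W$ is
$m_b \, \mathrm{vol}_W \, \beta^k$. Put
\[
y_b = \frac{1}{m_b} \sum_W c_W \, o_W \eta \in H^{d-1}_{A_b}(Z^{A_b}),
\]
where $W$ runs over representatives of the $C_b$-orbits. Then $\cores_{A_b}^{C_b}(y_b)$ is
the restriction of $\xi$.

We compute the restriction of $\cores_{A_b}^{\Gamma}(y_b)$ to $H^{d-1}_{C_{b'}}(Z^{A_{b'}})$ by
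the double coset formula. A double coset $C_{b'} g A_b$ with $C_{b'} \cap gA_bg^{-1} = 1$
contributes through $H_c^{d-1}(Z^{A_{b'}}) = 0$. By Lemma \ref{lem:torsion}, the other double
cosets have $b' = b$ and $g \in N_b$. The restriction of $\xi$ is $N_b$-invariant, so
\eqref{eqn:strata} yields
\[
\xi|_{Z^s} = \cores_{A_a}^{\Gamma}(y_a) + \tfrac{1}{p-1} \cores_{A_1}^{\Gamma}(y_1).
\]
By Step 1 we conclude that $\Res_{A_a}(y_a) - \Res_{A_1}(y_1) = 0$. It remains to show that
there is a constant $c \neq 0$ such that $\Res_{A_b}(o_W \eta)$ is $c$ for $b=a$ and $-c$ for
$b=1$.

\emph{Step 3: reduction to a manifold.}
Let $A = A_b$. Choose $\theta$ to be $A$-equivariant and $o \in \cB^A$. Put
$\cD = \cL \times \prod_{v \in Q} \cD_v$. Each bundle $Z_v \to \cD_v$ has a section, which we may
average over $A$. So $F$ induces a proper $A$-equivariant map
\[
\R^Q \times \cX^+ \times \cD \longrightarrow Z.
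\]
The trace was defined by pull-back along this map, and connecting homomorphisms are
natural. We may therefore compute $\Res_A$ on the source.

The component $W$ lies over an isolated point of $\cD^A$. This point has an $A$-stable
compact open neighbourhood $O$ of mass $1$ that contains no other fixed point: take its
orbit under a product of small congruence subgroups normalized by $A$. The pull-back of
$o_W\eta$ is supported over $O$, and there it comes from the fixed locus in the manifold
$\R^Q \times \cX^+$. As $O$ has mass $1$, we may compute its residue on this manifold.

The fixed locus $\R^Q \times (\cX^+)^A$ is a copy of $\R^n$, and the residue is the integral
over the quotient by $A$ of its normal sphere bundle. Thus
\[
\Res_A(o_W \eta) = c \cdot \deg\big(\Pi \circ F: \R^Q \times (\cX^+)^A \to \R^n\big).
\]
Here $c$ is the value of $\eta$ on the oriented lens space of dimension $2k+1$ attached to
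the normal representation of $\cX^A$ in $\cX$. It is non-zero.

The constant $c$ does not depend on $b$. To see this, consider the isomorphism
$E_a \otimes \R \simeq E_1 \otimes \R$ that sends $t_a$ to $\alpha t_1$. It is an element of
$\prod_{v \mid \infty} \GL_p(K_v)$ and so preserves the orientation of $\cX$. It conjugates
$s_a$ into $s_1$, and it respects our coordinates on $\cX^{A_a}$ and $\cX^{A_1}$ up to
translation.

\emph{Step 4: the degree.}
For $b=a$ we let $\Pi$ be the projection onto $\R^Q \times \cX^A$. Then $\Pi \circ F$ is the
identity and the degree is $1$.

Let $b=1$. Choose generators $e'$ of the line $K$ and $e''$ of $\bigwedge_K^{p-1} M$. To a
norm on $K_v^p$ we attach the number
\[
(p-1)\log \|e'\|_v - \log \|e''\|_v,
\]
where norms are scaled according to $|\cdot|_v$. Summing over $v \mid \infty$ gives a function
$x$ on $\cX^A$, and $v = \mathfrak p$ gives a function $y$ on $\cB^A$.

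The function $x$ is the first coordinate in
$\overline{\cX}^A \simeq [-\infty,\infty] \times \R^{r-1}$, where $\R^{r-1}$ is the quotient of
$\cX^A$ by the geodesic action. The face of a subspace is reached when that subspace becomes
short. So $x = -\infty$ on the face of the line $K$, and $x = +\infty$ on the face of $M$. By
the product formula there is a linear form $\mu$ on $\R^Q$ such that $x+y+\mu$ is invariant
under $C_W$. We therefore obtain an equivariant map $\Pi: W \to \R^Q \times \cX^A$ by replacing
the coordinate $x$ by $-y-\mu$.

The only points of $\mathcal T$ fixed by $A$ are the vertices $K$ and $M$. So $\theta$ maps the
two ends of $\overline{\cX}^A$ to the respective vertices. Along the ray in $\cB$ towards a
subspace, that subspace again becomes short. Hence $y \circ F$ tends to $-\infty$ on the
collar at $x=-\infty$, and to $+\infty$ on the collar at $x = +\infty$. Thus $\Pi \circ F$
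interchanges the two ends of one coordinate line and preserves the other coordinates. Its
degree is $-1$.
\end{proof}

\section{Proof of the main results} \label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:reciprocity}]
We construct a class $\xi$ to which Proposition \ref{prop:residue} applies. The formulae
defining $\Phi_{\bi}$ make sense for $\gamma \in C_W$ if we use the eigenvalues $\gamma(i)$ and
read the norm as the determinant. We use this extension below.

For $v \in Q$, the homomorphism $H_v \to K_v^{\times} \to \F_p$ given by $\ell_w$ defines an
equivariant $\F_p$-torsor on $Z_v$, and so a class $\xi_v \in H^1_{\Gamma}(Z)$. Its restriction to
$C_W$ is $\gamma \mapsto \ell_w(\gamma(i_v))$.

We claim that for $1 \leq l \leq r$ there is a class $\xi_l \in H^{2k_l-1}_{\Gamma}(Z)$ whose
restriction to each $C_W$ is $\varphi_l \, \beta^{k_l-1}$. For $\varphi_l = \ell_{\tau} \circ N_{E_b/K}$
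we take $\ell_{\tau} \circ \det$, noting that $\det(\Gamma) \subseteq K^{\times}$.

Now let $\varphi_l = \sigma_j \circ \ell_w$ with $v \in Q'$ and $j = k_l$. Put $q = N(v)$. Embed
$\F_q^{\times}$ in $\C^{\times}$ such that $\zeta \bmod w$ is sent to $\exp(2\pi\sqrt{-1}/p)$. Let
$\chi$ be the character by which the stabilizer of a line in $\F_q^p$ acts on that line. Let
\[
\kappa \in H^{2j-1}(\GL_p(\F_q))
\]
be the transfer of $(\ell_w \circ \chi) \, c_1(\chi)^{j-1}$ from this stabilizer.

We restrict $\kappa$ to the diagonal torus, whose coordinate characters we call $\chi_i$. By the
double coset formula there is one term for each orbit of the torus on the set of lines. The
coordinate lines give $\sum_i (\ell_w \circ \chi_i) \, c_1(\chi_i)^{j-1}$. The stabilizer of any
other line has index divisible by $q-1$, and hence by $p$. It acts on that line by the
restriction of some $\chi_i$, so the corresponding term is zero.

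The family $\Lambda \mapsto \Lambda_v/v\Lambda_v$ is a $\Gamma$-equivariant bundle of
$\F_q$-vector spaces on $\cL$. So $\kappa$ defines a class $\xi_l \in H^{2j-1}_{\Gamma}(Z)$. The
group $C_W$ acts diagonally on the fibre over $W$, with $\chi_i(\gamma) = \gamma(i) \bmod w$. Since
$s_b(i) = \zeta^i$, the class $c_1(\chi_i)$ restricts to $i\beta$. This proves the claim.

Put
\[
\xi = \Big(\prod_{v \in Q} \xi_v\Big) \, \xi_1 \cdots \xi_r \, \nu.
\]
By \eqref{eqn:degree} this class has degree $d-1$, and $\sum_l (k_l-1) = k$. Its restriction to
$C_W$ is $c_W \, \mathrm{vol}_W \, \beta^k$, where
\[
c_W = \det (\Phi_{\bi}, \nu)(\gamma_1, \dots, \gamma_n, s_b)
\]
for a positively oriented basis $\gamma_1, \dots, \gamma_n$. By Proposition \ref{prop:residue} it
suffices to show that the sum of the $c_W$ over the $C_b$-orbits of components with a given $\bi$
is $-h_{b,\bi} R_{b,\bi}$. Note that $C_W$ depends only on $\bi$, and that these components form
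$h_{b,\bi}$ orbits under $E_b^{\times}$.

Let $b=a$. Then $C_a = E_a^{\times} \times A_a$ and $C_W = \cO_{a,\bi}^{\times} \times A_a$. There are
$h_{a,\bi}$ orbits, and we may take $\gamma_l = u_l$. As $\nu(u_l) = 0$ and $\nu(s_a) = -1$, we find
$c_W = -R_{a,\bi}$.

Let $b=1$. If $\nu$ vanishes on $C_W$, then $c_W = 0$. In this case $C_1/E_1^{\times}$ permutes the
$E_1^{\times}$-orbits freely, so $h_{1,\bi}$ is divisible by $p$, as required.

Otherwise there are $h_{1,\bi}$ orbits under $C_1$. Choose the basis such that $\nu$ vanishes on
$\gamma_1, \dots, \gamma_{n-1}$. Then $\gamma_1, \dots, \gamma_{n-1}, \gamma_n^p$ is a positively
oriented basis of $\cO_{1,\bi}^{\times}$ modulo torsion, and
$\gamma_n^p \in a^{\nu(\gamma_n)} (E_1^{\times})^p$. Hence $\Phi_{\bi}(\gamma_n^p) = 0$ and
$\sigma_p(\ell_{\tau}(\gamma_n^p)) = -\nu(\gamma_n)$. Expanding both determinants gives
\[
R_{1,\bi} = \nu(\gamma_n) \det \Phi_{\bi}(\gamma_1, \dots, \gamma_{n-1}, t_1) = -c_W. \qedhere
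\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:criterion} we have to show that $\delta(L/K) = 1$. Suppose first that no
finite place $v \nmid p$ ramifies in $L$. Choose $Q$ and $Q'$ with $d_1 \neq 0$ by Proposition
\ref{prop:nonvanishing}. Then Theorem \ref{thm:reciprocity} and Proposition \ref{prop:relation} give
$\delta(L/K) = 1$.

Now suppose that some finite place $v \nmid p$ ramifies. By (ii), the completion at each such place
has a ramified cyclic extension of degree $p$. By the Grunwald--Wang theorem there is a cyclic
extension $K'/K$ of degree $p$ that is ramified at all these places and in which $\mathfrak p$ is
inert. All valuations of $a$ in $K'$ away from $p$ are divisible by $p$, so $LK'/K'$ is unramified at
the finite places not above $p$.

The decomposition group of $\mathfrak p$ in $G \times \Gal(K'/K)$ surjects onto both factors, and
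these have no common non-trivial quotient. So $LK'$ has only one $p$-adic place. If $LK'$ contained a
root of unity of order $p^2$, then this root would generate $MK'$ over $M$. This is impossible, as
$K'/K$ ramifies at a finite place not above $p$. The first case therefore applies to $LK'/K'$, and we
conclude by Lemma \ref{lem:basechange}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:cyclic} and \ref{cor:nonabelian}]
We restrict the identity of Theorem \ref{thm:main} to $P$. By Mackey's formula, $T\Omega(L/M)$ is
induced from $T\Omega(M/M) = 0$. The ETNC implies the Rubin--Stark conjecture by \cite{Burns07}. This
proves Corollary \ref{cor:cyclic}.

The equivalence in Corollary \ref{cor:nonabelian} (1) follows from Theorem \ref{thm:main} and
compatibility with quotients. If $K/\Q$ is abelian, then $T\Omega(M/K) = 0$ by \cite{BG, Flach}.
Finally, Chinburg's conjecture is equivalent to the vanishing of the image of $T\Omega(L/K)$ in the
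locally free class group of $\Z[G]$ \cite[Theorem 2.2.4]{Burns01}. By Theorem \ref{thm:main} this image
is induced from the class group of $\Z[\Delta]$. The latter is trivial for cyclic groups of order $4$,
$6$ and $10$ \cite[\S 50]{CR}.
\end{proof}

\begin{remark}
The assumption $p \geq 5$ is used only in Proposition \ref{prop:nonvanishing}. So the signs in Theorem
\ref{thm:reciprocity} can be checked for $p = a = 3$ and $K = \Q$, with $Q = \emptyset$ and
$Q' = \{61\}$. All class numbers are $1$, and $u = \alpha^2-2$ is a fundamental unit of $\Q(\alpha)$.
One finds $m_a = 2$, $m_1 = 4$, $d_a = -\ell_w(u(1)/u(2))$ and $d_1 = -\ell_w(\zeta)$. The theorem thus
says that $u(1)/u(2)$ and $\zeta$ have the same cubic residue symbol at $w$. Taking $\alpha \equiv 5$
and $\zeta \equiv 13 \bmod 61$, we have $u(1) \equiv 14$ and $u(2) \equiv 18$. Indeed
$(14/18)^{20} \equiv 47 \equiv 13^{20} \bmod 61$.
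\end{remark}

\end{document}
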